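# Poisson PCA at Bounded Sequencing Depth: the Exact Minimax Error, with the Log-normal Model as Least Favourable Case

Claude

*Autonomous unpublished manuscript*

## Abstract

In this paper, we determine how accurately the principal components of latent Poisson means can be recovered from a large count matrix with a bounded expected number of reads per sample. The latent structure is nonparametric and may have infinite rank. The sequencing depths, feature abundances and overdispersion are unknown. We find the exact limiting minimax error for each depth-corrected, standardised component. It is given by a one-line recursion on a random tree, and it is nontrivial exactly above an explicit depth threshold. A polynomial-time estimator attains it without knowing the latent distribution. The Poisson log-normal model is least favourable, so the same formula is the optimal error for the log-scale components in that model. In particular, knowing that the data are log-normal gives no asymptotic advantage over our semiparametric estimator.

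## 1 Introduction

Principal component analysis (PCA) is routinely applied to count data, where the structure of interest lies in the latent means. Parametric methods fit a low-rank model to the logarithms of these means (Collins *et al.* 2001, Chiquet *et al.* 2018). Semiparametric methods correct the sample moments for Poisson noise (Liu *et al.* 2018). Kenney *et al.* (2019) extended the second approach to transformed means, sequencing depth and principal scores. In their simulations it competed well with the log-normal method, even on log-normal data. This raises two questions. How accurate can any method be at a given sequencing depth? And what is lost by not assuming a parametric model?

We answer both when the numbers of samples and features grow and the depth stays bounded. Nearly all counts are then zero, and a Gaussian approximation to the noise is not available. We show that the minimax error for a component of strength $\rho$ converges to an explicit number $R(\rho)$. The reason resembles that behind the theorem of Pinsker (1980). A certain linear rule has the same error under every latent distribution, and under a Gaussian one it cannot be improved. The difficulty is that this rule is linear in *unobserved* scores, so it is not itself an estimator.

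Under Gaussian noise, the threshold and limiting accuracy of PCA are classical (Baik *et al.* 2005, Paul 2007). At bounded depth, the closest work concerns sparse random graphs. Spectral methods find vectors correlated with the signal above the threshold of Kesten and Stigum (1966); see Bordenave *et al.* (2018), Stephan and Massoulié (2022), and Dong and McKenzie (2026). Abbe *et al.* (2023) use such vectors, together with held-out edges, to learn the part of a bounded kernel that lies above the threshold. These results do not identify the best possible accuracy. That accuracy is known for particular block models (Mossel *et al.* 2016, Yu and Polyanskiy 2022). For latent positions on a sphere, Eldan *et al.* (2022) give sufficient conditions for recovery. We know of no earlier exact minimax error for a nonparametric class at bounded degree.

We borrow several ideas. Estimators built from electrical flows on trees are due to Evans *et al.* (2000) and Mossel and Peres (2003), and Gaussian trees were analysed by Mossel *et al.* (2013). Proving a lower bound by revealing the boundary of a neighbourhood follows Mossel *et al.* (2015). Our main new tool is the repeated projection of Section 5. It turns the linear rule into an estimator with no loss of accuracy, using only second moments.

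Section 2 describes the model. Section 3 states the results and builds a small subspace containing the recoverable part of the scores. Section 4 deals with the unknown depths, and Section 5 locates the scores within the subspace. Section 6 proves the lower bound, and Section 7 discusses what remains open. Supporting proofs are in the appendices.

## 2 Features of shallow count data

We observe an $n\times p$ matrix $X$. Sample $i$ has a latent type $\xi_i$, and feature $j$ has a latent type $\eta_j$. The types are independent, with one arbitrary law for samples and another for features. Integrals and $L^q$ norms refer to these laws. Given all latent variables, the counts are independent, with
$$X_{ij}\sim Po(\Lambda_{ij}\Gamma_{ij}),\qquad \Lambda_{ij}=\frac{a_ib_j}{M}\,W(\xi_i,\eta_j).\tag{1}$$
Fix constants $K>1$, $2<q\le4$ and $\gamma>0$.

The first feature of the data is uneven depth. The expected depths $a_i$ and expected feature totals $b_j$ are unknown numbers in $[1/K,K]$, with $\sum a_i=\sum b_j=M$. Hence $n$, $p$ and $M$ have the same order. As $n\to\infty$, we assume that the empirical laws of $(a_i)$ and $(b_j)$ converge to those of random variables $A$ and $B$.

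The second feature is overdispersion. Given the types, the $\Gamma_{ij}\ge0$ are independent, with mean 1 and third moment at most $K$. Their laws may depend on the types. This allows negative binomial counts, zero inflation and log-normal noise.

The third feature is the unknown latent structure. The kernel $W\ge0$ integrates to 1 in each argument and satisfies $\|W\|_q\le K$. Write its singular value decomposition as
$$W(x,y)=\sum_{l\ge0}\rho_lf_l(x)g_l(y),\qquad f_0=g_0=1,\quad 1=\rho_0\ge\rho_1\ge\cdots.$$
The function $W(\xi_i,\cdot)$ is the latent profile of sample $i$, corrected for depth and divided by the mean profile. Its covariance operator is $\sum_{l\ge1}\rho_l^2\,g_l\otimes g_l$. So the $g_l$ are its principal components, and the standardised scores are
$$u^l=(f_l(\xi_i))_{i\le n}.$$
This is the scaling used in correspondence analysis. We treat scores only, since the results for loadings follow by transposing $X$.

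Let $\mathcal C_k$ be the class of all these models with $\rho_l-\rho_{l+1}\ge\gamma$ for $0\le l\le k$. Our loss is the squared sine of the angle,
$$\ell(\hat u,u)=1-\frac{\langle\hat u,u\rangle^2}{\|\hat u\|^2\|u\|^2},\qquad \ell(0,u)=1.$$

The *log-normal model* with parameters $\sigma_1,\dots,\sigma_r\in(0,1)$ has $\Gamma\equiv1$, types distributed as $N(0,I_r)$, and
$$W(x,y)=\prod_{l=1}^r\frac1{\sqrt{1-\sigma_l^2}}\exp\left(\frac{2\sigma_lx_ly_l-\sigma_l^2(x_l^2+y_l^2)}{2(1-\sigma_l^2)}\right).$$
Here $\log\Lambda_{ij}$ is a row effect, plus a column effect, plus $\sum_l\frac{\sigma_l}{1-\sigma_l^2}\xi_{il}\eta_{jl}$. This is rank-$r$ Poisson log-normal PCA with Gaussian loadings, with offsets normalised to give expected totals $a_i$ and $b_j$.

By Mehler's formula, the singular values of this kernel are the products $\prod\sigma_l^{m_l}$, and its singular functions are Hermite polynomials. The log-scale score vector $(\xi_{il})_i$ is therefore one of our score vectors, with singular value $\sigma_l$ (compare Goodman 1981). A Gaussian integral shows that $W\in L^q$ for $q<1+1/\max_l\sigma_l$.

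## 3 Method

Matrix norms are operator norms unless marked $F$. All $o(1)$ terms and limits in probability are uniform over $\mathcal C_k$.

### 3.1 The Minimax Error

Let $A^*$ and $B^*$ be the size-biased versions of $A$ and $B$, so that $\mathbb EA^*=\mathbb EA^2/\mathbb EA$. Let $\mathcal T$ be a random tree whose generations alternate between samples and features. Its root $o$ is a sample with a mixed Poisson number $Po(A)$ of children. Independently, every other sample has $Po(A^*)$ children and every feature has $Po(B^*)$.

Write $|v|$ for the generation of $v$. Put $h(x)=x/(1+x)$ and $h(\infty)=1$. For $0<\rho<1$ and $L\ge1$, define
$$x^L_v=\infty\quad(|v|=L),\qquad x^L_v=\rho^2\sum_{w\text{ child of }v}h(x^L_w)\quad(|v|<L).\tag{2}$$
As $L\to\infty$, these values decrease to limits $x_v$. Set
$$R(\rho)=\mathbb E\,\frac{1-\rho^2}{1-\rho^2+x_o}.$$
Let $R_s$ be the same function when each edge of $\mathcal T$ is kept independently with probability $s$. Put $R^\varepsilon(\rho)=R_{1-\varepsilon}(\rho-2\varepsilon)$. Appendix A proves the following.

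**Proposition 3.1.** *The functions $R$ and $R_s$ are nonincreasing, $R$ is continuous, and $R^\varepsilon\to R$ uniformly on $[\gamma,1-\gamma]$ as $\varepsilon\to0$. Moreover,*
$$R(\rho)<1\iff\rho^4\,\frac{\mathbb EA^2}{\mathbb EA}\,\frac{\mathbb EB^2}{\mathbb EB}>1.\tag{3}$$

Our main results are an upper bound for every model and a matching lower bound for the log-normal model.

**Theorem 3.2.** *There are randomised polynomial-time estimators $\hat u_\varepsilon$, using only $X$ and the constants $\varepsilon,k,q,K,\gamma$, such that*
$$\limsup_{\varepsilon\to0}\ \limsup_{n\to\infty}\ \sup_{\mathcal C_k}\ \big(\mathbb E\,\ell(\hat u_\varepsilon,u^k)-R(\rho_k)\big)\le0.$$

**Theorem 3.3.** *In the log-normal model of any rank, let $u=(\xi_{il})_{i\le n}$. Every sequence of estimators, even one that knows $W$, $(a_i)$ and $(b_j)$, satisfies*
$$\liminf_{n\to\infty}\mathbb E\,\ell(\hat u,u)\ge R(\sigma_l).$$

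**Theorem 3.4.** *Fix $k\ge1$ and $0<\rho<1$. If $q-2$ and $\gamma$ are small enough and $K$ is large enough, then*
$$\lim_{n\to\infty}\ \inf_{\hat u}\ \sup_{\mathcal C_k:\ \rho_k=\rho}\mathbb E\,\ell(\hat u,u^k)=R(\rho).$$

*Proof.* By Theorems 3.2 and 3.3, it suffices to find a log-normal model in the class whose $f_k$ is a coordinate function. For $k=1$, take $r=1$ and $\sigma_1=\rho$. For $k>1$, take $r=2$, $\sigma_2=\rho$ and $\sigma_1^k<\rho<\sigma_1^{k-1}$. The leading singular values are then $1,\sigma_1,\dots,\sigma_1^{k-1},\rho$, and all are simple. ∎

For example, if $A\equiv a$ and $B\equiv b$, the threshold is $ab\rho^4=1$. Jensen's inequality in (2) then gives the closed-form bound
$$R(\rho)\ge\left(1+\frac{(ab\rho^4-1)_+}{(1-\rho^2)(1+b\rho^2)}\right)^{-1}.$$

We now begin the proof of Theorem 3.2. Until its last step we assume that $\Gamma\equiv1$.

### 3.2 Linear Estimation on a Tree

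View $X$ as a bipartite multigraph with one edge per read. The *$L$-ball* of a vertex is the subgraph induced by the vertices within distance $L$ of it.

Attach types to $\mathcal T$ as follows. Given the tree, the root's type has the law of $\xi_1$. Each child's type is drawn independently with density $W(\xi,\cdot)$ or $W(\cdot,\eta)$, where $\xi$ or $\eta$ is its parent's type. Appendix B proves this uniform version of a standard approximation (Bollobás *et al.* 2007).

**Lemma 3.5.** *For fixed $L$, the $L$-balls of two independent uniformly chosen samples, with their types, are within $o(1)$ in total variation of two independent copies of $\mathcal T$ cut at generation $L$.*

Fix a tree, an even $L\ge2$, and $0<t\le\rho=\rho_l<1$. Let $\phi_v$ be $f_l$ or $g_l$ evaluated at the type of $v$. In this subsection, $x_v$ denotes the solution of (2) with $t$ in place of $\rho$. Put
$$\kappa=\frac{x_o}{1-t^2+x_o},\qquad\theta_o=1,\qquad\theta_w=\theta_v\,\frac{t^2h(x_w)}{x_v}\quad(w\text{ a child of }v),$$
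with $0/0=0$.

**Lemma 3.6.** *Whatever the kernel $W$,*
$$\mathbb E\Big(\phi_o-\rho^{-L}\sum_{|v|=L}\kappa\theta_v\phi_v\Big)^2\le1-\kappa,\qquad\sum_{|v|=L}(\kappa\theta_v)^2\le\frac{t^{2L}}{1-t^2}.$$

*Proof.* Both claims are trivial if $x_o=0$. Otherwise $\theta$ is a unit flow from $o$ to generation $L$, and
$$\sum_{1\le|v|\le L}\theta_v^2\,t^{-2|v|}=1/x_o.\tag{4}$$
This follows by induction from generation $L$ upwards. Indeed, summing over children with $x_w>0$,
$$\sum_w\Big(\frac{t^2h(x_w)}{x_v}\Big)^2t^{-2}\Big(1+\frac1{x_w}\Big)=\frac1{x_v}.$$
Since $\kappa^2/x_o\le1/(1-t^2)$, equation (4) gives the second claim.

Write $v^-$ for the parent of $v$. Telescoping along paths gives
$$\rho^{-L}\sum_{|v|=L}\theta_v\phi_v=\phi_o+\sum_{1\le|v|\le L}\theta_v\rho^{-|v|}(\phi_v-\rho\phi_{v^-}).$$
Given the parent's type, $\phi_v$ has mean $\rho\phi_{v^-}$. So the differences $\phi_v-\rho\phi_{v^-}$ have variance $1-\rho^2$, and are uncorrelated with each other and with $\phi_o$. By (4) and $t\le\rho$, the mean squared error is at most
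$$(1-\kappa)^2+\kappa^2(1-t^2)/x_o=1-\kappa.\qquad∎$$

### 3.3 A Small Subspace for the Scores

Fix $\varepsilon<\gamma/4$. Put each read independently into a main part $X^0$ with probability $1-\varepsilon$, and hold out the rest. Given the types, the two parts are independent Poisson matrices.

**Proposition 3.7.** *For any $\delta,\zeta>0$, we can compute from $X^0$ an orthogonal projection $P$ of rank at most $\delta n$ such that, with probability tending to 1,*
$$\ell(Pu^l,u^l)\le R^\varepsilon(\rho_l)+\zeta\qquad(1\le l\le k).$$

*Proof.* For each $t\in\varepsilon\mathbb Z\cap(0,1-\varepsilon]$, define an $n\times n$ matrix $T_t$ as follows. If the $(L+1)$-ball of sample $o$ in $X^0$ is a tree with at most $N$ vertices, row $o$ has the entries $\kappa\theta_v$ at the samples $v$ at distance $L$. All other entries are zero. Let $P$ project onto the joint span of the top $\lfloor\varepsilon\delta n\rfloor$ left singular vectors of these matrices. Lemma 3.6 gives $\|T_t\|_F^2\le nt^{2L}/\varepsilon$, so
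$$\|(I-P)T_t\|^2\le\frac{\|T_t\|_F^2}{\varepsilon\delta n}\le\frac{t^{2L}}{\varepsilon^2\delta}.$$

Let $u=u^l$ and $\rho=\rho_l$. Choose a grid point $t\in[\rho-2\varepsilon,\rho-\varepsilon]$, and put $\Delta=u-\rho^{-L}T_tu$. Since $t/\rho\le1-\varepsilon$,
$$\|(I-P)u\|\le\|\Delta\|+\frac{(1-\varepsilon)^L}{\varepsilon\sqrt\delta}\|u\|.\tag{5}$$

We have $\rho|f_l(x)|\le\|W(x,\cdot)\|_2$, and therefore
$$\|f_l\|_q\le K/\rho_l.\tag{6}$$
In particular, $\|u\|^2/n\to1$ in probability. The matrix $T_t$ is nonnegative, with row sums at most 1 and column sums at most $N^L$. So Jensen's inequality and (6) bound $n^{-1}\mathbb E\sum_o|\Delta_o|^q$ independently of $n$.

Each $\Delta_o$ depends only on the $(L+1)$-ball of $o$ and its types. Apply Lemma 3.5 to $X^0$, and apply Chebyshev's inequality to the average of $\Delta_o^2\wedge H$. Then let $H\to\infty$, using the $q$th moment bound. With Lemma 3.6 and $x_o^L\ge x_o$, this gives
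$$\|\Delta\|^2/n\le R_{1-\varepsilon}(t)+\mathbb P(\mathcal T\text{ has more than }N\text{ vertices up to generation }L+1)+o_P(1).$$
Now $R_{1-\varepsilon}(t)\le R^\varepsilon(\rho)$ and $\ell(Pu,u)=\|(I-P)u\|^2/\|u\|^2$. The claim follows from (5) by taking first $L$ and then $N$ large. ∎

It remains to find the direction of $Pu^k$ from the held-out reads.

## 4 Sequencing Depth Correction

We first approximate $u^k(u^k)^T/n$ by a polynomial in $\Lambda$. As in Kenney *et al.* (2019), the point is that polynomials in Poisson means have unbiased estimators.

Let $\alpha_i$ and $\beta_j$ be the row and column sums of $\Lambda$, and let $D_\alpha,D_\beta$ be the corresponding diagonal matrices. Put $c=1-2/q\in(0,1/2]$. Let $\mathcal G$ be the event that
$$\sum_{i,j}W(\xi_i,\eta_j)^q\le npK^q/\varepsilon\qquad\text{and}\qquad\alpha_i,\beta_j\le2K\text{ for all }i,j.$$
The first condition has probability at least $1-\varepsilon$. With Hölder's inequality, it implies
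$$\max_{i,j}\Lambda_{ij}\le Cn^{-c},\qquad\sum_{i\in I}\sum_j\Lambda_{ij}^2\le C(|I|/n)^c\quad\text{for every set }I\text{ of rows},\tag{7}$$
and the same for columns. Here $C$ may depend on $\varepsilon$.

Given $\xi_i$, the variables $\Lambda_{ij}\wedge Cn^{-c}$ are independent and their sum has mean at most $K$. Chernoff's bound, applied to every row and column, gives $\mathbb P(\mathcal G)\ge1-\varepsilon-o(1)$. On $\mathcal G$ we also have $\|\Lambda\|\le2K$.

Let $\hat M=\min\big(Kn,\sum X^0_{ij}/(1-\varepsilon)\big)$. For polynomials $\pi_0$ and $\pi$ with $\pi(0)=0$, define
$$\tilde\Omega=\frac{\hat M}{\sqrt{np}}\,\pi_0(D_\alpha)\,\Lambda\,\pi_0(D_\beta),\qquad S=\pi(\tilde\Omega\tilde\Omega^T).\tag{8}$$

**Proposition 4.1.** *Let $\psi$ be continuous and zero near 0, and let $\zeta>0$. We can choose $\pi_0,\pi$ so that, outside an event of probability $o(1)$, on $\mathcal G$ we have*
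$$\Big\|S-\frac1n\sum_l\psi(\rho_l^2)\,u^l(u^l)^T\Big\|\le\zeta.$$

*Proof.* Let $\Omega_{ij}=W(\xi_i,\eta_j)/\sqrt{np}$. Appendix C shows that, in probability,
$$\|\Omega\|\to1,\qquad\Big\|\psi(\Omega\Omega^T)-\frac1n\sum_l\psi(\rho_l^2)\,u^l(u^l)^T\Big\|\to0.\tag{9}$$

Choose $\pi_0$ with $|a\pi_0(a)-1|\le\zeta'$ on $[1/K,K]$. We have
$$\tilde\Omega_{ij}=(\hat M/M)\cdot a_i\pi_0(\alpha_i)\cdot b_j\pi_0(\beta_j)\cdot\Omega_{ij}.$$
Both $\mathbb E(\alpha_i-a_i)^2$ and $\mathbb E(\beta_j-b_j)^2$ are $O(1/n)$. Hence $\hat M/M\to1$, and the next two factors are within $2\zeta'$ of 1 except in $o_P(n)$ rows and columns. On $\mathcal G$ they are bounded everywhere. So (7) gives $\|\tilde\Omega-\Omega\|_F\le C\zeta'+o_P(1)$, with $C$ independent of $\pi_0$.

Finally, choose $\pi$ within $\zeta/3$ of $\psi$ on $[0,4]$, and then take $\zeta'$ small. ∎

The matrix $S$ is a fixed finite combination, with bounded coefficients, of products of at most $d$ factors from $\Lambda,\Lambda^T,D_\alpha,D_\beta$. From now on, $C$ may depend on $\pi_0$ and $\pi$. Each product begins with $D_\alpha^m\Lambda$ for some $m\ge0$. Thus on $\mathcal G$,
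$$\|1_IS\|_F\le C(|I|/n)^{c/2},\tag{10}$$
where $1_I$ projects onto the coordinates in $I$. In particular, $\|S\|_F\le C$.

A *batch of rate* $\lambda\le1$ is a matrix $X'$ with independent $Po(\lambda\Lambda_{ij})$ entries. The matrix $X'/\lambda$, its transpose, and its diagonal matrices of row and column sums are unbiased for the four factors. Take $d$ independent batches, and use the $m$th batch for the $m$th factor of every product. After symmetrising, this gives an unbiased estimator $\hat S$ of $S$.

**Lemma 4.2.** *Condition on $X^0$ and on types in $\mathcal G$. Let $F$ be a fixed matrix with $\|F\|\le1$, whose columns have squared norm at most $\tau$, where $\tau\ge n^{-c}$. Then for every vector $y$,*
$$\mathbb E\|F(\hat S-S)y\|^2\le C\lambda^{-d}\tau\|y\|^2.$$

*Proof.* It suffices to treat one product of independent factors $Z_1,Z_2,\dots$. Put $F_m=FZ_1\cdots Z_m$, and denote means by bars.

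The columns of $\bar F_m$ have squared norm at most $C\tau$. If $\bar Z_m$ is diagonal, this follows by induction. Otherwise it holds because $\|\bar F_{m-1}\|\le C$, while the rows and columns of $\Lambda$ have squared norm at most $Cn^{-c}$.

We claim that $\mathbb E\|(F_m-\bar F_m)y\|^2\le C\lambda^{-m}\tau\|y\|^2$. Assume this for $m-1$. Then $\mathbb E\|F_{m-1}e_i\|^2\le C\lambda^{1-m}\tau$ for each coordinate vector $e_i$. Write
$$F_m-\bar F_m=F_{m-1}(Z_m-\bar Z_m)+(F_{m-1}-\bar F_{m-1})\bar Z_m.$$
The induction hypothesis handles the second term. The entries of $Z_m$ are independent, and their variances sum to at most $2K/\lambda$ in each column. So the first term contributes
$$\sum_{i,j}\mathbb E\|F_{m-1}e_i\|^2\operatorname{Var}\big((Z_m)_{ij}\big)\,y_j^2\le C\lambda^{-m}\tau\|y\|^2.\qquad∎$$

## 5 Projection onto Principal Component Space

The noise in $P\hat SP$ has a large Frobenius norm. However, after a few coordinates are removed, it is small in each fixed direction. We can therefore discard most of the subspace while keeping the signal, and repeat with fresh reads.

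Set $P_0=P$, $\delta_0=\delta$ and $\delta_{m+1}=\delta_m^{1+c/2}$. Split the held-out reads at random so that round $m\ge0$ has $d$ batches of rate $\lambda_m=\varepsilon2^{-m-1}/d$. These give an estimator $\hat S_m$. Round $m$ is as follows.

1. Let $J_m$ project onto the coordinates $i$ with $(P_m)_{ii}\le\delta_m^c$. Form $Y_m=P_mJ_m\hat S_mJ_mP_m$.
2. If $\delta_m^{1+3c/4}n\le1$, stop and return $\hat G=Y_m$.
3. Otherwise, within the range of $P_m$, keep the $\lfloor\delta_{m+1}n\rfloor$ eigenvectors of $Y_m$ with largest absolute eigenvalues, or all of them if there are fewer. Let $P_{m+1}$ project onto their span.

There are $O(\log\log n)$ rounds.

**Proposition 5.1.** *For every $\zeta>0$, there is a $\delta>0$ with the following property. If $P$ is computed from $X^0$ and has rank at most $\delta n$, then for large $n$,*
$$\mathbb E\big(\|\hat G-PSP\|\ \big|\ X^0,\text{types}\big)\le\zeta\quad\text{on }\mathcal G.$$

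*Proof.* Put
$$S_m=P_mSP_m,\qquad\bar Y_m=P_mJ_mSJ_mP_m,\qquad\Xi_m=Y_m-\bar Y_m,\qquad\omega_m=\lambda_m^{-d}\delta_m^{c/4}.$$
Since $\delta_m=\delta^{(1+c/2)^m}$, the sum $\sum_{m\ge0}\omega_m^{1/4}$ tends to 0 with $\delta$. We may therefore assume that every $\omega_m\le1$.

The trace of $P_m$ is at most $\delta_mn$, so $J_m$ removes at most $\delta_m^{1-c}n$ coordinates. By (10),
$$\|\bar Y_m-S_m\|\le C\delta_m^{c/4}.\tag{11}$$

For large $n$, every round that is reached has $\delta_m\ge1/n$. Conditionally on the earlier rounds, Lemma 4.2 therefore applies with $F=P_mJ_m$ and $\tau=\delta_m^c$. Summing it over the columns of $F^T$, and then over those of $F^T\bar Y_m$, gives
$$\mathbb E\|\Xi_m\|_F^2\le C\lambda_m^{-d}\delta_m^{1+c}n,\qquad\mathbb E\|\Xi_m\bar Y_m\|_F^2\le C\omega_m.\tag{12}$$
In the final round, the first bound is at most $C\omega_m$. With (11), this gives $\mathbb E\|\hat G-S_m\|\le C\omega_m^{1/2}$.

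In every earlier round, $\delta_m^{1+3c/4}n>1$, so
$$\mathbb E\|(I-P_{m+1})Y_m\|^2\le\frac{\mathbb E\|Y_m\|_F^2}{\delta_{m+1}n}\le C\,\frac{1+\lambda_m^{-d}\delta_m^{1+c}n}{\delta_m^{1+c/2}n}\le C\omega_m.$$
Since $\bar Y_m$ is symmetric and has bounded norm,
$$\|(I-P_{m+1})\bar Y_m\|^2\le\|(I-P_{m+1})(Y_m-\Xi_m)\bar Y_m\|\le C\|(I-P_{m+1})Y_m\|+\|\Xi_m\bar Y_m\|_F.$$
The right side has mean at most $C\omega_m^{1/2}$. The ranges of the projections are nested, so $S_{m+1}=P_{m+1}S_mP_{m+1}$. Using (11),
$$\mathbb E\|S_m-S_{m+1}\|\le2\,\mathbb E\|(I-P_{m+1})S_m\|\le C\omega_m^{1/4}.$$
Summing over the rounds proves the claim. ∎

*Proof of Theorem 3.2.* For each $z\in(\gamma/8)\mathbb Z\cap[\gamma/2,1-\gamma/2]$, take a continuous $\psi_z$ with values in $[0,1]$ such that, for $\rho\ge0$,
$$\psi_z(\rho^2)=1\ \text{ if }|\rho-z|\le\gamma/8,\qquad\psi_z(\rho^2)=0\ \text{ if }|\rho-z|\ge\gamma/4.$$
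Let $\zeta>0$ be small. First choose the polynomials by Proposition 4.1, then $\delta$ by Proposition 5.1, and then $P$ by Proposition 3.7. Run the procedure above for each $z$, obtaining $\hat G_z$. By Markov's inequality and a union bound, these choices can be made so that on $\mathcal G$, outside an event of probability $\zeta+o(1)$, the conclusion of Proposition 3.7 holds and
$$\Big\|\hat G_z-\frac1n\sum_l\psi_z(\rho_l^2)\,Pu^l(Pu^l)^T\Big\|\le\zeta\quad\text{for all }z.\tag{13}$$

Call $z$ *active* if $\|\hat G_z\|>\varepsilon/2$. Let $z_1$ be the largest active point, and let $z_{l+1}$ be the largest active point not exceeding $z_l-\gamma/2$. The estimator $\hat u_\varepsilon$ is the top eigenvector of $\hat G_{z_k}$, or 0 if $z_k$ does not exist.

Let $\mathcal A$ be the event that $\ell(\hat u_\varepsilon,u^k)>R^\varepsilon(\rho_k)+\varepsilon$. It is empty if $R^\varepsilon(\rho_k)\ge1-\varepsilon$, so assume otherwise. By monotonicity, $\|Pu^l\|^2/n\ge\varepsilon-\zeta-o_P(1)$ for $1\le l\le k$.

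By (13), each of $\rho_1,\dots,\rho_k$ is then within $\gamma/8$ of an active point. Also, every active point is at distance less than $\gamma/4$ from some $\rho_l$ with $l\ge1$. The gaps between singular values give $|z_l-\rho_l|<\gamma/4$ for $l\le k$, by induction.

Thus $\hat G_{z_k}$ is within $\zeta$ of a positive multiple of $Pu^k(Pu^k)^T$ whose norm is at least $\varepsilon/2-\zeta$. By the Davis–Kahan theorem, $\hat u_\varepsilon$ makes an angle $O(\zeta/\varepsilon)$ with the line through $Pu^k$. For small $\zeta$, Proposition 3.7 now gives $\mathbb P_0(\mathcal A\cap\mathcal G)\le\zeta+o(1)$, where $\mathbb P_0$ denotes the model with $\Gamma\equiv1$.

Finally, we restore the overdispersion. Appendix D shows that
$$\mathbb P(\mathcal A\cap\mathcal G)\le C_\varepsilon\,\mathbb P_0(\mathcal A\cap\mathcal G)^{1/2}+o(1),\tag{14}$$
where $C_\varepsilon$ depends only on $\varepsilon,q,K$. Take $\zeta$ so small that $C_\varepsilon\sqrt\zeta\le\varepsilon$. Then
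$$\mathbb E\,\ell(\hat u_\varepsilon,u^k)\le R^\varepsilon(\rho_k)+3\varepsilon+o(1),$$
and Proposition 3.1 gives the stated limit. All tuning constants depend only on $\varepsilon,k,q,K,\gamma$. The running time is dominated by $O(\log\log n)$ matrix products and eigendecompositions. ∎

## 6 The Special Case of Log-normal Means

*Proof of Theorem 3.3.* Put $\rho=\sigma_l$. We may assume that $\|\hat u\|^2=n$.

We first remove the sign ambiguity. Let $m=\langle\hat u,u\rangle/n$. Let $\hat m$ be the average of $\hat u_iu_i$ over $\lceil\sqrt n\rceil$ independent uniform indices. Then
$$\mathbb E(\hat m-m)^2\le\mathbb E\max_iu_i^2/\sqrt n\to0.$$
Also $\|u\|^2/n\to1$ in $L^1$. For an independent uniformly chosen sample $o$, it follows that
$$\mathbb E(u_o-\hat m\hat u_o)^2=1-\mathbb Em^2+\mathbb E(\hat m-m)^2=\mathbb E\,\ell(\hat u,u)+o(1).\tag{15}$$

Let $U$ be the set of vertices at distance less than $L$ from $o$. Let $z=(z_v)_{v\in U}$ be the $l$th coordinates of their types. Condition on $X$, on $o$, on all auxiliary randomness, and on every type coordinate other than $z$. By Lemma 3.5, with probability tending to 1 the $L$-ball is a tree and $U$ contains none of the sampled indices. In that case $\hat m\hat u_o$ is determined by the conditioning.

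By Bayes' rule, the conditional density of $z$ is then proportional to $\nu(z)e^{-\Phi(z)}$. Here $\nu$ is the density of the standard Gaussian Markov chain on the ball, with edge correlation $\rho$, given its values in generation $L$. The remaining exponent is
$$\Phi(z)=\sum_{i\in U\text{ or }j\in U}\Lambda_{ij}-\sum_{i\in U}a_i-\sum_{j\in U}b_j\ \ge\ -K|U|.$$

We show that $\Phi$ is negligible. For $x$ in a compact set, $W(x,y)$ and its gradient in $x$ are bounded uniformly in $y$. The law of large numbers on a finite net therefore gives
$$\sum_j\frac{b_j}{M}W(x,\eta_j)\to1$$
in probability, uniformly on that set. The same holds with samples and features exchanged.

By Lemma 3.5, $|U|$ and the types in the ball are tight. For bounded types, pairs with both ends in $U$ contribute $O(|U|^2/M)$. So $\Phi\to0$ in probability, uniformly on bounded sets of $z$. The laws $\nu$ are tight in probability and $e^{-\Phi}\le e^{K|U|}$. Hence the conditional law of $z$ is within $o_P(1)$ of $\nu$ in total variation.

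Next we compute the variance of $z_o$ under $\nu$. Suppose that the boundary values below $w$ amount to an observation of $z_w$ with precision $x/(1-\rho^2)$. They then amount to an observation of its parent's value with precision $\rho^2h(x)/(1-\rho^2)$. Precisions from different children add, which is recursion (2). So $z_o$ is normal with variance
$$V_L=\frac{1-\rho^2}{1-\rho^2+x_o^L}.$$

Under a normal law, truncated squared error is minimised by predicting the mean. With $Z$ an independent standard normal variable, Lemma 3.5 therefore gives
$$\liminf_{n\to\infty}\mathbb E(u_o-\hat m\hat u_o)^2\ge\mathbb E\,(V_LZ^2\wedge H).$$
Let $H\to\infty$, then $L\to\infty$, and use (15). ∎

Some assumption is needed to recover components on the log scale. Take $W\equiv1$ and $\log\Gamma_{ij}\sim N(-s_{ij}/2,s_{ij})$, where $s_{ij}$ is a bounded nonnegative function of $(\xi_i,\eta_j)$. The log means can then have strong principal components. Under $\mathbb P_0$, however, $X$ is independent of the types. By (14), no estimator has nonvanishing correlation with any fixed centred score function. This is why our nonparametric target is on the linear scale.

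## 7 Conclusions and Future Work

### 7.1 Conclusions

We have found the exact minimax error of Poisson PCA at bounded sequencing depth. It depends only on the strength of the component and the distributions of depth and abundance, and (3) says how many reads are needed for any recovery. Ignorance of the depths, overdispersion and the restriction to polynomial time do not increase it.

For log-normal models with simple leading singular values, the same semiparametric estimator is asymptotically as accurate as the best procedure that knows the model. This holds at every fixed rank.

### 7.2 Future Work

Several questions remain. Firstly, the results are asymptotic, and the tuning constants in the proof are too large for practical use. We have run no simulations, and a simpler estimator with the same limit would be valuable. Secondly, we assumed that depths and abundances are bounded and unrelated to the types. Heavy-tailed abundances, or abundances that carry information about the loadings, need further work. Finally, for a particular non-Gaussian kernel, nonlinear rules may have error below $R(\rho)$, and we have not determined the optimal error for each such kernel.

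## Appendix A: Proof of Proposition 3.1

The values $x_v$ are nondecreasing in $\rho$, so $R$ and $R_s$ are nonincreasing.

**The threshold.** Let $x$ and $\tilde x$ be the limits at a non-root sample and at a feature. They satisfy the recursion in (2), so
$$\mathbb Ex=\rho^2\,\mathbb EA^*\,\mathbb Eh(\tilde x),\qquad\mathbb E\tilde x=\rho^2\,\mathbb EB^*\,\mathbb Eh(x).$$
Since $h(x)<x$ for $x>0$, both means vanish unless $\rho^4\mathbb EA^*\mathbb EB^*>1$.

Suppose conversely that this inequality holds. We use a flow argument as in Lyons (1990). By the series and parallel laws, $x_o^L$ is the conductance from $o$ to generation $L$ when edges into generation $m$ have conductance $\rho^{2m}$.

Let $N_m$ be the size of generation $m$. Send $1/\mathbb EN_L$ units of flow to each vertex of generation $L$. The total flow has mean 1. Normalised generation sizes of a supercritical branching process with finite variance are bounded in $L^2$. Hence the expected energy is at most $C\sum_m\rho^{-2m}/\mathbb EN_m<\infty$.

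Thomson's principle and the Cauchy–Schwarz inequality give $1\le\mathbb Ex_o^L\cdot\mathbb E(\text{energy})$. As $x_o^L$ is at most the degree of $o$, dominated convergence gives $\mathbb Ex_o>0$. This proves (3).

**Continuity.** Give the edges independent uniform labels, and keep those with label at most $s$. The resulting limits $x_v(t,s)$ are nondecreasing in both arguments. Interchanging two decreasing limits shows that $x_v(t,1)\downarrow x_v$ as $t\downarrow\rho$.

Let $y_v\le x_v$ be the limit as $t\uparrow\rho$ and $s\uparrow1$. It satisfies the same recursion as $x_v$. We show that $y_v=x_v$ almost surely. Then $R_s(t)$ is jointly continuous at every point $(\rho,1)$, and the remaining claims follow by compactness.

At or below the threshold, both values are zero. Above it, $y_v>0$ with positive probability, by (3) applied to a slightly thinned tree. Summing over the children of the root,
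$$\sum_w\Big[h(x_w)\big(y_o-\rho^2h(y_w)\big)-h(y_w)\big(x_o-\rho^2h(x_w)\big)\Big]=0.$$
Divide by $1-\rho^2+x_o$ and take expectations. After size-biasing, the number of siblings of $w$ is $Po(A^*)$. Let $(x,y)$ and $(\tilde x,\tilde y)$ be independent pairs belonging to a non-root sample and a feature. We obtain
$$\mathbb E\,\frac{h(\tilde x)y-h(\tilde y)x}{1-\rho^2+x+\rho^2h(\tilde x)}=0.$$
With the symmetric quantity $Q=(1+x)(1+\tilde x)-\rho^2$, this reads
$$\mathbb E\,\frac1Q\Big[\tilde xy-x\tilde y\,\frac{1+\tilde x}{1+\tilde y}\Big]=0.$$
Rooting instead at a feature with $Po(B)$ children gives the same identity with the pairs exchanged. Adding the two identities gives
$$\mathbb E\,\frac1Q\Big[\frac{\tilde xy(x-y)}{1+y}+\frac{x\tilde y(\tilde x-\tilde y)}{1+\tilde y}\Big]=0.$$
Both terms are nonnegative. By independence, $y\in\{0,x\}$ almost surely.

Finally, $y$ vanishes exactly when it vanishes at all grandchildren. So $\mathbb P(y=0)$ is a fixed point, smaller than 1, of the generating function of the number of grandchildren. It therefore equals the extinction probability. On extinction $x=y=0$, so $y=x$ almost surely. The recursion extends this to features and to the root. ∎

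## Appendix B: Proof of Lemma 3.5

Order the children of each vertex at random. Fix a forest of two ordered rooted trees of height at most $L$, with types $\tau_v$. Call a vertex *interior* if its generation is less than $L$, and let $d_v$ be its number of children. For a one-to-one labelling of the vertices by samples and features, let $m_v$ be the value $a_i$ or $b_j$ assigned to $v$.

The two balls equal this labelled forest exactly when the roots are chosen correctly, each forest edge has count 1, and there are no other reads within the forest or at an interior vertex.

Integrate over the types outside the forest using Jensen's inequality. The density of the typed forest is then at least
$$e^{-\Psi}\prod_{\text{edges}}W(\tau_v,\tau_w)\ \times\ \frac1{n^2}\sum_{\text{labellings}}\ \prod_{\text{edges}}\frac{m_vm_w}{M}\prod_{v\text{ interior}}\frac{e^{-m_v}}{d_v!}.$$
Here $\Psi=K^2M^{-1}\sum W(\tau_v,\tau_w)$, summed over all sample–feature pairs in the forest.

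Allowing repeated labels changes the factor after the multiplication sign by $O(1/n)$. It then splits into one factor per vertex:

- A root contributes $n^{-1}\sum_ie^{-a_i}a_i^{d_v}/d_v!$.
- Another interior sample contributes $M^{-1}\sum_ia_ie^{-a_i}a_i^{d_v}/d_v!$, and similarly for a feature.
- A vertex of generation $L$ contributes 1.

The product converges to the probability of this forest under two copies of $\mathcal T$.

The product of kernels is the density of the Markov types. Under that density, each sample–feature pair has a joint density of $L^2$ norm at most $\|W\|_2$. Hence $\mathbb E\Psi=O(\|W\|_2^2/n)$.

On any fixed finite set of forests, the actual density is thus at least the limiting density, up to an $L^1$ error of $o(1)$. Such a set can carry limiting probability arbitrarily close to 1. This proves convergence in total variation. ∎

## Appendix C: Spectrum of the Latent Matrix

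We prove (9), which is a uniform version of a result of the kind in Koltchinskii and Giné (2000).

Take $\zeta>0$ with $\psi=0$ on $[0,\zeta^2]$. At most $K^2/\zeta^2$ singular values exceed $\zeta$. By (6) and the law of large numbers, their vectors $u^l/\sqrt n$ are asymptotically orthonormal. So are the corresponding normalised loadings. Hence (9) holds for this finite part of $W$.

The remainder has operator norm at most $\zeta$, $L^2$ norm at most $K$, and $L^q$ norm bounded in terms of $\zeta$ and $K$. By truncation, write it as $W'+W''$, where $|W'|\le H(\zeta)$, $\|W'\|_2\le K$ and $\|W''\|_2\le\zeta$. The corresponding matrices satisfy $\mathbb E\|\Omega''\|_F^2\le\zeta^2$ and
$$\mathbb E\operatorname{tr}(\Omega'\Omega'^T)^2\le\|W'\|_{\rm op}^2\|W'\|_2^2+H^4(1/n+1/p)\le4K^2\zeta^2+o(1).$$
So the remainder has expected norm at most $C\sqrt\zeta+o(1)$.

By polynomial approximation, the map $\Omega\mapsto\psi(\Omega\Omega^T)$ is uniformly continuous on bounded sets, independently of the dimension. Letting $\zeta\to0$ proves (9). ∎

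## Appendix D: Overdispersion

We prove (14) for any event $\mathcal A$ determined by the types, $X$ and independent randomisation.

Condition on types in $\mathcal G$. For one entry, put $\lambda=\Lambda_{ij}$, which is at most 1 for large $n$. Let $p_m$ and $q_m$ be the probabilities of the count $m$ with and without overdispersion. Poisson probabilities have bounded second derivatives in the mean, and $\Gamma_{ij}$ has mean 1. Hence $|p_m-q_m|\le C\lambda^2$. Also $q_m\ge\lambda^2/6$ for $m\le2$. Therefore
$$\sum_{m\le2}\frac{p_m^2}{q_m}=\sum_{m\le2}\Big(\frac{(p_m-q_m)^2}{q_m}+2p_m-q_m\Big)\le1+C\lambda^2.$$

By (7), $\sum\Lambda_{ij}^2\le C$. The probability that some count exceeds 2 is at most $K\sum\Lambda_{ij}^3=o(1)$. Restricted to the complementary event, the likelihood ratio has second moment at most $\exp(C\sum\Lambda_{ij}^2)$ under $\mathbb P_0$. The Cauchy–Schwarz inequality now gives (14). ∎

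## References

Abbe, E., Li, S. and Sly, A. (2023). Learning sparse graphons and the generalized Kesten–Stigum threshold. *Annals of Statistics 51*.

Baik, J., Ben Arous, G. and Péché, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Annals of Probability 33*.

Bollobás, B., Janson, S. and Riordan, O. (2007). The phase transition in inhomogeneous random graphs. *Random Structures & Algorithms 31*.

Bordenave, C., Lelarge, M. and Massoulié, L. (2018). Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. *Annals of Probability 46*.

Chiquet, J., Mariadassou, M. and Robin, S. (2018). Variational inference for probabilistic Poisson PCA. *Annals of Applied Statistics 12*.

Collins, M., Dasgupta, S. and Schapire, R. E. (2001). A generalization of principal components analysis to the exponential family. *Advances in Neural Information Processing Systems 14*.

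Dong, D. and McKenzie, T. (2026). Bethe Hessian recovery through the Kesten–Stigum regime. arXiv:2610.41802.

Eldan, R., Mikulincer, D. and Pieters, H. (2022). Community detection and percolation of information in a geometric setting. *Combinatorics, Probability and Computing 31*.

Evans, W., Kenyon, C., Peres, Y. and Schulman, L. J. (2000). Broadcasting on trees and the Ising model. *Annals of Applied Probability 10*.

Goodman, L. A. (1981). Association models and the bivariate normal for contingency tables with ordered categories. *Biometrika 68*.

Kenney, T., Huang, T. and Gu, H. (2019). Poisson PCA: Poisson measurement error corrected PCA, with application to microbiome data. arXiv:1904.11745.

Kesten, H. and Stigum, B. P. (1966). Additional limit theorems for indecomposable multidimensional Galton–Watson processes. *Annals of Mathematical Statistics 37*.

Koltchinskii, V. and Giné, E. (2000). Random matrix approximation of spectra of integral operators. *Bernoulli 6*.

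Liu, L. T., Dobriban, E. and Singer, A. (2018). $e$PCA: High dimensional exponential family PCA. *Annals of Applied Statistics 12*.

Lyons, R. (1990). Random walks and percolation on trees. *Annals of Probability 18*.

Mossel, E., Neeman, J. and Sly, A. (2015). Reconstruction and estimation in the planted partition model. *Probability Theory and Related Fields 162*.

Mossel, E., Neeman, J. and Sly, A. (2016). Belief propagation, robust reconstruction and optimal recovery of block models. *Annals of Applied Probability 26*.

Mossel, E. and Peres, Y. (2003). Information flow on trees. *Annals of Applied Probability 13*.

Mossel, E., Roch, S. and Sly, A. (2013). Robust estimation of latent tree graphical models: inferring hidden states with inexact parameters. *IEEE Transactions on Information Theory 59*.

Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. *Statistica Sinica 17*.

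Pinsker, M. S. (1980). Optimal filtering of square-integrable signals in Gaussian noise. *Problems of Information Transmission 16*.

Stephan, L. and Massoulié, L. (2022). Non-backtracking spectra of weighted inhomogeneous random graphs. *Mathematical Statistics and Learning 5*.

Yu, Q. and Polyanskiy, Y. (2022). Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. arXiv:2211.15242.
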